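% Claude. Autonomous unpublished manuscript
\documentstyle{amsppt}
\magnification=1200 \NoBlackBoxes
\def\P{\Bbb P}
\def\C{\Bbb C}
\def\O{\Cal O}

\topmatter
\title Rational curves with as many singularities as
the count of constants allows
\endtitle
\rightheadtext{Rational curves with many singularities}
\abstract Fix finitely many types of curve singularities with
smooth branches. We show that there is an irreducible rational
curve of degree $d$ in $\P^n$ with any prescribed number of points
of each type, moving in a smooth family of the expected dimension,
as soon as that dimension exceeds a constant independent of $d$.
In $\P^2$ one may also prescribe any number of cusps allowed by
Pl\"ucker's formula, less a constant. For families of the expected
dimension these bounds are sharp up to the additive constant.
\endabstract
\endtopmatter
\document

The rational curves of degree $d$ in $\P^n$ depend on $(n+1)d+n-3$
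parameters, and each singular point uses up a definite number of
them. The singularities costing one parameter are the cusp, the
tacnode and the triple point in $\P^2$ [DH], and the node in
$\P^3$. The degrees of the corresponding divisors are computed in
Ran's paper [R1] and the papers cited there. Before one can
enumerate curves with many such points, one must know whether they
exist and whether the conditions imposed are independent. Our
purpose is to answer this in the whole range permitted by the count
of constants, apart from a margin that does not grow with $d$.
Thus there are rational plane curves with $3d-C$ tacnodes and
triple points in any proportion, and rational curves in $\P^3$ with
$4d-C$ nodes, all imposing independent conditions (Corollary 7).
The same holds in every $\P^n$ for singularities with any number of
smooth branches and any orders of contact (Theorem 1). In the plane
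one may add cusps, subject to just one more inequality, that of
Pl\"ucker (Theorem 5).

For plane curves with only nodes and cusps the rational case is
classical (cf. [L]). For other singularities there is a large
literature on existence, see [GLS], [M], [Ro] and the survey [GS].
The general criteria known to us compare the total number of
conditions, nodes included, with a quadratic function of $d$, and
leave a margin at least linear in $d$. For rational curves the whole
problem lies within such a margin. An interesting special rational
curve with many triple points was recently found by Orevkov [O].
In $\P^3$, a general $\delta$-nodal rational curve has a
nondegenerate model of degree $d$ only if $\delta\le 4(d-3)/3$ [GH],
so we reach about three times the Brill--Noether range; see [B] for
earlier work on nodal curves with special moduli.

The difficulty is that each time two curves are joined and the node
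is smoothed, a new parameter appears, and this too must be used up.
We take a long chain winding many times around a cycle of two
rational curves, and put one branch of every singular point on a
fixed auxiliary curve. Each link is given enough conditions to
determine both the link and the smoothing of the next node. Winding
chains occur in the work of Bryan--Leung [BL] and Chen [C] on K3
surfaces. The device of attaching lines, which we use to remove
unwanted singularities, comes from [HH], [KMM], [GHS]. We do not
treat singular branches other than the ordinary plane cusp, nor do
we find the best constant.

We start with some standard facts; the ground field is $\C$.
A {\it tree} is a map $f:X\to\P^n$, $n\ge2$, nonconstant on each
component, from a connected nodal curve of arithmetic genus 0.
A {\it smoothing} is a nearby map with domain $\P^1$. We call $f$
{\it immersed} if it is a local embedding. Its normal bundle $N_f$
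is then the dual of the kernel of $f^*\Omega_{\P^n}\to\Omega_X$.
For a component $Y$ we write $N_Y$ for the normal bundle of $f|_Y$.
Put
$$\theta=\frac{n+1}{n-1}.$$

\proclaim{Theorem 0} Let $f$ be a tree of degree $d$.\par
(i) The deformation space $D(f)$ is smooth of dimension
$(n+1)d+n-3$. The deformations keeping a given node form a smooth
hypersurface.\par
(ii) If $f$ is immersed, the tangent space to $D(f)$ is $H^0(N_f)$.
The sections of $N_f|_Y$ are the sections of $N_Y$ with at most a
simple pole at each node, in the direction of the other branch.
A section smooths a node to first order exactly when it has a pole
there.\par
(iii) If moreover $X=\P^1$, then $N_f$ is a sum of $n-1$ line
bundles of degrees at least $d$, adding up to $(n+1)d-2$. The least
of these degrees, denoted $\mu(f)$, is at least $\theta d-3$ for
general $f$.
\endproclaim

See [FP] for (i) and [GHS, \S2] for (ii). The last assertion holds
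because the degrees differ by at most 1 for general $f$ when
$d\ge n$ [S], [R2], and because $d\ge\theta d-2$ when $d<n$.

If $f'$ is a smoothing of an immersed tree $f$ with components
$Y_j$, then
$$\mu(f')\ge\sum\mu(Y_j).\tag 1$$
Indeed, let $\Delta$ consist of $\mu(Y_j)$ general points on each
$Y_j$ and one more on $Y_1$. Adding the components one at a time,
starting from $Y_1$, we find $H^1(N_f(-\Delta))=0$. Now use
semicontinuity.

Next we describe the singularities. A {\it type} $S$ consists of an
integer $r\ge2$ and positive integers $k_{ij}=k_{ji}$, for
$1\le i\ne j\le r$, with
$$k_{ij}\ge\min(k_{ih},k_{hj}).\tag 2$$
Given $r$ smooth branches through a point, choose coordinates
$(x,y)\in\C\times\C^{n-1}$ in which they are graphs $y=\phi_i(x)$.
They have type $S$ if $\phi_i-\phi_j$ vanishes to order exactly
$k_{ij}$ at $x=0$. For $n=2$ these are all the topological types
with smooth branches. Set
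$$\ell_i=\max_{j<i}k_{ij},\qquad \ell=\sum_{i=2}^r\ell_i,\qquad
c(S)=(n-1)\ell-1,\tag 3$$
and choose $j(i)<i$ attaining the maximum. Thus $c=1$ for a plane
tacnode or triple point, and $c=n-2$ for a node. The plane node is
the only type with $c=0$.

By (2), a small deformation of the branches again has a point of
type $S$ exactly when, for some small $x_0$,
$$\phi_i\equiv\phi_{j(i)}\mod (x-x_0)^{\ell_i},\qquad
i=2,\dots,r.\tag 4$$
Let $w$ be the leading coefficient of $\phi_1-\phi_2$. Take a
coordinate in which $w$ is nonzero. The vanishing of the
$(\ell_2-1)$st derivative of that coordinate of $\phi_1-\phi_2$
determines $x_0$ as a function of the first two branches. There
remain $c(S)$ equations. Those coming from the index $i$ form the
{\it $i$th block}; they involve only the first $i$ branches.

First-order normal displacements $\eta_i$ of the branches satisfy
the linearized equations exactly when, for some $\xi\in\C$,
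$$\eta_i-\eta_j+\xi(\phi_i'-\phi_j')\equiv0\mod x^{k_{ij}}
\quad\text{for all }i\ne j.\tag 5$$
We then call them {\it admissible}. If $\eta_1=\dots=\eta_{i-1}=0$,
the linearized $i$th block says
$$\eta_2\in\C\,w\,x^{\ell_2-1}+(x^{\ell_2})\quad(i=2),\qquad
\eta_i\in(x^{\ell_i})\quad(i\ge3).\tag 6$$
In each case the codimension equals the number of equations in the
block. So (5) has codimension $c(S)$, which is therefore independent
of the numbering of the branches. Numbering a given branch last, we
see that for $r\ge3$ deleting it lowers $c$.

A {\it marking} of type $S$ on a tree is an ordered $r$-tuple of
distinct smooth points of $X$, at which $f$ is an immersion and
whose branches have type $S$. For $n=2$ we may also mark a smooth
point of $X$ at which $f$ has an ordinary cusp $(t^2,t^3)$. This
contributes one equation, $y'(t_0)=0$, where $t_0$ is the critical
point of $x(t)$. Distinct markings are required to be disjoint,
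{\it except that several tuples may have the same first point}.

The equations of all the markings define a germ $Z(f)\subset D(f)$,
whose members inherit the markings. We call $f$ {\it regular} if
these equations have independent differentials. Regularity survives
small deformations in $Z(f)$ and the omission of markings. We call
$f$ {\it clean} if $X=\P^1$, $f$ is birational, and the singular
points of its image are as follows: one for each marking, with no
further branch through it, and otherwise only ordinary nodes if
$n=2$ and none if $n\ge3$. For clean $f$, the germ $Z(f)$ is the
equisingular family. Regularity says that it is smooth of the
expected dimension, or T-smooth in the language of [GS].

\proclaim{Theorem 1} Let $S_1,\dots,S_s$ be types in $\P^n$ with
$c(S_i)>0$. There is a constant $C$ such that, whenever
$m_1,\dots,m_s\ge0$ and
$$\sum m_i\,c(S_i)\le(n+1)d-C,\tag 7$$
there is a nondegenerate clean regular rational curve of degree $d$
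with exactly $m_i$ points of type $S_i$.
\endproclaim

Conversely, any regular curve has $\sum m_ic(S_i)\le(n+1)d+n-3$.
The proof requires two lemmas and a proposition.

\proclaim{Lemma 2} Let $f_1,f_2$ be regular marked maps of $\P^1$.
Move $f_2$ by a general projectivity taking a general point of it to
a general point of $f_1$, and join the two there. The resulting tree
has a regular smoothing carrying all the markings, which is clean if
$f_1$ and $f_2$ are.
\endproclaim
\demo{proof} Any pair of first-order deformations of $f_1,f_2$ comes
from a deformation keeping the node, after adding an infinitesimal
projectivity to the second. This addition does not affect the
linearized equations. So the equations are independent on the
hypersurface where the node is kept, and $Z(f)$ is transverse to it.

Suppose $f_1,f_2$ are clean. By Kleiman transversality their images
have no further intersection if $n\ge3$, and meet transversely at
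smooth points if $n=2$. Hence a smoothing in $Z(f)$ is clean.
\qed\enddemo

\proclaim{Lemma 3} Let $f:\P^1\to\P^n$ be regular, and an immersion
away from its marked cusps. By attaching a general line and
smoothing, we obtain a regular map whose markings are pairwise
disjoint. After doing so at most twice more, we obtain a clean
regular map.
\endproclaim
\demo{proof} Since $f$ is locally injective and $\P^1$ has no
nontrivial unramified cover, $f$ is birational. Let $A\subset\P^1$
be the finite set of points over the singularities of the image.
Let $J$ be the space of jets of high order of sections of
$f^*T_{\P^n}$ at $A$. Let $H\subset J$ come from the global
sections, and let $K\subset J$ be the kernel of the linearized
equations. Regularity gives $H+K=J$.

We claim that, given finitely many linear functionals $\lambda$ on
$J$, each nonzero on $K$, one can attach a line and smooth it,
keeping the markings, so that no $\lambda$ vanishes on the
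first-order term at $A$.

Write $f$ as a vector $F(t)$ of polynomials of degree at most $d$,
with $\infty\notin A$, and consider
$$F+G+\frac{\epsilon v}{t-z}.\tag 8$$
Here $G$ is a small vector of polynomials of degree at most $d$, and
$z\in\C$, $v\in\C^{n+1}$ are general. For $\epsilon\ne0$ this is a
smoothing of the union of $f$ with the line joining $F(z)$ to $v$.
Let $u(z,v)\in J$ be the jet defined by $v/(t-z)$. These jets span
$J$, because a nonzero functional on jets at $A$, applied to
$1/(t-z)$, gives a nonzero rational function of $z$.

No $\lambda$ vanishes identically on the affine space
$(u(z,v)+H)\cap K$. This is clear if $\lambda\ne0$ on $H\cap K$.
Otherwise there is a functional $\Lambda\ne0$ on $J$ equal to
$\lambda$ on $K$ and to 0 on $H$, and on our affine space $\lambda$
has the constant value $\Lambda(u(z,v))\ne0$. By the implicit
function theorem, a general element of the affine space is tangent
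to an arc (8), with $G=G(\epsilon)$, satisfying all the equations.
Its members are regular for small $\epsilon\ne0$. This proves the
claim. As the line is general, the only singularities created away
from $A$ are ordinary nodes, and those only for $n=2$. We apply the
claim three times.

(a) Suppose two markings have the same first point. Take a local
vector field on $\P^n$ which is nonzero and tangent to the common
branch. Apply it to the other branches of one marking, leaving all
else fixed. This is an element of $K$ which slides one singular
point along the common branch and fixes the other. So we may take
for $\lambda$ the relative velocity of the two first points. The
markings become disjoint.

(b) Call a marking, or a single unmarked point of $A$, a {\it
group}. Translating all the branches of one group by a constant
vector is now an element of $K$. Consider two branches through the
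same point, in different groups.

Suppose both are smooth, and the difference of their graphs has
leading term $wx^k$. After deformation the difference is
$$x^k(w+O(x))+\epsilon(\eta+O(x,\epsilon)),$$
where $\eta\in\C^{n-1}$ takes arbitrary values on $K$. For $n\ge3$
we arrange that $\eta\notin\C w$. The branches become disjoint, and
we are done. For $n=2$ we arrange that $\eta\ne0$. The $k$ zeros are
then simple, so the branches meet only transversely.

If one branch is a cusp, we arrange that its velocity relative to
the other is not along the tangent line of the other. The cuspidal
point then leaves the other branch.

(c) Finally let $n=2$, and consider three concurrent branches, not
all in one group. One of them lies in a group containing neither of
the other two. Those two are transverse or belong to one marking.
In either case they continue to meet in a single nearby point, which
varies holomorphically. Translating the group of the first branch
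moves that branch off this point to first order. So the claim
removes all such concurrences.\qed\enddemo

We come to the main construction. The estimate on $\mu$ is there for
the sake of the induction.

\proclaim{Proposition 4} Let $S$ be a type with $c=c(S)>0$, and let
$\gamma>0$. There is a constant $C$ such that for each $m\ge0$ there
is a regular immersion $f:\P^1\to\P^n$ with $m$ disjoint markings of
type $S$, whose degree $d$ satisfies
$$d\le\frac{cm}{n+1}+C,\qquad \mu(f)\ge(\theta-\gamma)d-C.$$
\endproclaim
\demo{proof} We use induction on $r$, and may assume
$\gamma\le\theta/(nc)$. Number the branches so that
$k_{12}=\max_jk_{1j}$. By (2),
$$k_{1j}=\min(k_{12},k_{2j}),\qquad j\ge3.\tag 9$$
Let $S'$ be obtained by deleting the first branch. If $r=2$, a
marking of type $S'$ will mean a single point, with no equations.

{\it The links.} We first find a regular immersed rational curve
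$B$ of some degree $e\ge2$, with $M$ disjoint markings of type $S'$,
such that
$$cM=(n+1)e,\qquad\mu(B)\ge(\theta-\gamma)e.\tag 10$$
Take $e$ large and divisible by $c$, and define $M$ by (10). If
$r=2$, a general curve of degree $e$ will do. The same is true if
$S'$ is a plane node, since the number of nodes is quadratic in $e$.
Otherwise apply the induction hypothesis to $S'$, $\gamma/2$ and
$M$. It gives a curve of degree at most $e\,c(S')/c+C'$, which is
less than $e$. By Lemma 2 we may join to it a general rational curve
of the complementary degree. The estimate for $\mu(B)$ follows from
(1) and Theorem 0(iii), as $e$ is large. From now on $B,e,M$ are
fixed.

Choose general points $p,q\in B$. Let $B^*$ be the image of $B$
under a general projectivity fixing the images of $p$ and $q$. The
two curves have distinct tangents at both points. For $\nu>2r$, let
$B_0,\dots,B_\nu$ be copies of $B$ for even index and of $B^*$ for
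odd index. Join $B_b$ to $B_{b+1}$ at $p$ if $b$ is even, and at $q$
if $b$ is odd. This is an immersed chain.

For $0<b<\nu$, restrict the normal bundle of the chain to $B_b$, and
let $E_b$ be the subsheaf of sections vanishing at the node
$B_{b-1}\cap B_b$. It depends only on the parity of $b$. For each
parity fix a splitting
$$E_b=\bigoplus_{j=1}^{n-1}\O(a_j).$$
Theorem 0 gives
$$\sum(a_j+1)=(n+1)e=cM,\qquad a_j+1\ge\mu(B).$$
Consequently, by (10) and (3),
$$a_j+1\le\theta e+(n-2)\gamma e\le\theta e+\frac{\theta e}{c}
=\ell M.$$
So the integers $M_j=\ell M-a_j-1$ are nonnegative, and
$$\sum M_j=(n-1)\ell M-cM=M.$$

Distribute the $M$ markings of $B_b$ among the summands, giving
$M_j$ of them to the $j$th. For a marking $P=(t_2,\dots,t_r)$, let
$w_P$ be a general vector in the fibre at $t_2$ of its summand.
By (9), the germ
$$\phi_1=\phi_2+w_Px^{k_{12}}\tag 11$$
completes $P$ to a point of type $S$. We make these choices once for
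$B$ and once for $B^*$. Let $E_b'\subset E_b$ be the subsheaf
defined by the conditions (6) at all the points $t_i$ of all the
markings. By our choice of the $w_P$,
$$E_b'=\bigoplus\O(a_j-\ell M+M_j)=\O(-1)^{n-1}.$$
Hence
$$H^0(E_b)\longrightarrow E_b/E_b'\quad
\text{is an isomorphism.}\tag 12$$

{\it The tree.} Choose a rational curve $\Gamma$ which agrees to
high order with the $2M$ germs (11) at distinct parameter values
$u_P$, and which passes through a general point of $B$ with a
different tangent. Take its degree large, and take it general
otherwise. By Hermite interpolation, $\Gamma$ is then immersed, and
sections of $N_\Gamma$ have arbitrary jets of the relevant orders at
the $u_P$. Note that $\Gamma$ does not depend on $\nu$. Attach
$\Gamma$ to $B_0$, obtaining an immersed tree
$$f:X=\Gamma\cup B_0\cup\dots\cup B_\nu\to\P^n.$$

Let $0\le a<\nu-2r$, and let $P$ be a marking of $B$ if $a$ is even,
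of $B^*$ if $a$ is odd. Define a marking $(P,a)$ of type $S$ on $X$:
its first point is $u_P\in\Gamma$, and its $i$th point is the copy
of $t_i$ on $B_{a+2i}$. There are $M(\nu-2r)$ such markings, and
they are disjoint apart from their first points.

{\it Regularity.} Give the $i$th block of equations of $(P,a)$ the
{\it level} $b=a+2i$. Equations of level $b$ involve only
$\Gamma,B_0,\dots,B_b$. Let $V_b\subset H^0(N_f)$ consist of the
sections vanishing on $\Gamma,B_0,\dots,B_{b-1}$. Since $N_f$ is
globally generated on each component, sections extend along the
chain, so $V_b\to H^0(E_b)$ is onto.

On $V_b$ the linearized equations of level less than $b$ vanish.
Those of level $b$ reduce to conditions (6), and these are
independent by (12). The whole system is thus block triangular with
surjective diagonal blocks. Therefore $f$ is regular, and the
equations are independent already on $V_1$.

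{\it Smoothing.} As $Z(f)$ is smooth, it suffices to find, for each
node, an admissible section of $N_f$ with a pole there. For the node
$\Gamma\cap B_0$, take any section with a pole there and correct it
by an element of $V_1$.

For the other nodes, consider the cycle $Y=B\cup B^*$, joined at
both $p$ and $q$. The restriction of its normal bundle to either
component has summands of positive degree, so its sections take
arbitrary values at two points. Hence there is a section $\eta$ on
$Y$ with poles at both nodes. Since $B$ is regular, adding a section
of $N_B$ makes $\eta|_B$ admissible for the markings of type $S'$.
After adjusting this correction by an infinitesimal projectivity, we
may assume it vanishes at $p$ and $q$. It then extends by zero to
$Y$. Do the same on $B^*$.

Copy the corrected $\eta$ onto each of $B_1,\dots,B_{\nu-1}$. For a
marking $P$, let $\xi$ be as in (5) for the branches $2,\dots,r$,
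with $\xi=0$ if $r=2$. By (9), the displacement
$$\eta_1=\eta_2+\xi(\phi_2'-\phi_1')$$
satisfies (5) together with $\eta_2,\dots,\eta_r$. Choose a section
of $N_\Gamma$ with these jets at the $u_P$. On $B_0$ and $B_\nu$,
which carry no marked points, choose any sections matching at the
nodes. The resulting section of $N_f$ is admissible for every
$(P,a)$, and has a pole at every node of the chain.

So $f$ has a regular smoothing carrying all the markings. By Lemma 3
one more line makes them disjoint. The resulting immersion has
$$d=(\nu+1)e+\deg\Gamma+1,\qquad
\mu\ge(\nu+1)(\theta-\gamma)e,$$
the latter by (1). Take the least $\nu>2r$ with $M(\nu-2r)\ge m$,
and omit the surplus markings. As $e/M=c/(n+1)$, both estimates
follow.\qed\enddemo

\demo{proof of Theorem 1} By Proposition 4 and Lemma 3, for each $i$
there is a clean regular curve with $m_i$ points of type $S_i$, of
degree at most $m_ic(S_i)/(n+1)$ plus a constant. If $C$ is large,
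(7) shows that these degrees add up to at most $d-n$. Use Lemma 2 to
join these curves to each other and to a general rational curve of
the remaining degree. The last is nondegenerate, hence so is the
result.\qed\enddemo

Now let $n=2$, and allow cusps. For a rational plane curve of degree
$d\ge2$, the Wronskian of a parametrization has $3d-6$ zeros, and
vanishes twice at an ordinary cusp. So the number $\kappa$ of cusps
satisfies Pl\"ucker's inequality $2\kappa\le3d-6$. Up to a constant,
this is the only new restriction.

\proclaim{Theorem 5} Let $S_1,\dots,S_s$ be plane types with
$c(S_i)>0$. There is a constant $C$ such that, whenever
$\kappa,m_1,\dots,m_s\ge0$ and
$$\kappa+\sum m_i\,c(S_i)\le3d-C,\qquad 2\kappa\le3d-C,\tag 13$$
there is a clean regular rational plane curve of degree $d$ with
exactly $\kappa$ ordinary cusps and $m_i$ points of type $S_i$.
\endproclaim
\demo{proof} The classical source of curves with many cusps is
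duality, and we shall carry out the construction above on the dual
side. For this we must keep track of flexes.

\proclaim{Lemma 6} Suppose the nonlinear components of an immersed
plane tree have only simple flexes, none at a node. Suppose also
that each linear component meets just one other component, which is
nonlinear. Then any sufficiently close smoothing has only simple
flexes.
\endproclaim
\demo{proof} Near a node, in suitable affine coordinates, the
smoothing has an equation
$$xy-\beta x^3-\alpha y^3+\dots=\epsilon,\qquad\epsilon\ne0.$$
The omitted terms are multiples of $x^2y$ or $xy^2$, or have order
at least 4. If the branch tangent to $y=0$ is not inflectional,
$\beta$ has a nonzero limit. Put $x=\epsilon^{1/3}X$ and
$y=\epsilon^{2/3}Y$. In the limit we get $Y=\beta X^2+1/X$, which
has three simple flexes. Thus each noninflectional branch at a node
contributes three simple flexes. Together with the flexes of the
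components these number $3d-6$, so there are no others.\qed\enddemo

The dual of a smooth noninflectional branch $y=\phi(x)$ is again
smooth and noninflectional. It is the graph of the Legendre
transform
$$\phi^\vee(z)=zx-\phi(x),\qquad z=\phi'(x),$$
and a displacement $\eta$ of $\phi$ induces the displacement $-\eta$
of $\phi^\vee$. A {\it dual marking} of type $S$ is a tuple of
noninflectional branches whose duals have type $S$. Its equations
are (4) for the dual branches. Their linearized blocks therefore
still have the form (6), and the condition is invariant under
projectivities.

We claim that Proposition 4 holds for dual markings, with $f$ having
only simple flexes. The proof is the same, with the following
readings.

If $S'$ is a node, use the bitangents of $B$ in place of its nodes.
A general rational plane curve of large degree $e$ has only simple
flexes, and its dual has $2(e-2)(e-3)$ ordinary nodes. The germ (11)
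is taken in affine coordinates in the dual plane. It is
noninflectional for general $w_P$, and $\Gamma$ is made to agree
with its dual. We take $\Gamma$ noninflectional also at the point of
attachment. Being otherwise general, it has only simple flexes. The
displacement $\eta_1$ is computed in the dual plane. Of Lemma 3 only
step (a) is used, with a vector field on the dual plane. Finally,
all curves are joined at noninflectional points of their nonlinear
components, so Lemma 6 applies to every smoothing made.

Attaching further lines raises the degree and keeps the flexes
simple. So there is a constant $C_1\ge3$ such that, for every
$e\ge m\,c(S)/3+C_1$, we have a regular immersion $f$ of degree $e$
with $m$ dual markings of type $S$ and only simple flexes. Its dual
$f^\vee$ is given by $F\wedge F'$ and has degree $2e-2$. It has $m$
markings of type $S$ and $3e-6$ ordinary cusps, and is an immersion
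away from the cusps. Mark all the cusps.

We check that $f^\vee$ is regular. Let $W\subset D(f^\vee)$ be the
analytic subspace defined by the cusp equations, and let $G$
parametrize the family over $W$. Then $G\wedge G'$ vanishes along
$3e-6$ disjoint sections. Dividing by their equation gives a
deformation of $f$. By the identity
$$(F\wedge F')\wedge(F\wedge F')'=\det(F,F',F'')\,F,$$
this operation is inverse to dualizing deformations of $f$. Hence
$W\simeq D(f)$. In particular $W$ is smooth of codimension
$(6e-7)-(3e-1)=3e-6$, so the cusp equations are independent. On $W$
the remaining equations are those of the dual markings of $f$, which
are independent too.

By Lemma 3 we get a clean regular curve of degree at most $2e+1$.
Its equations being independent, we can violate any chosen cusp
equations while keeping all the others. This turns the chosen cusps
into nodes. We conclude that for any $m$ and any
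$\kappa'\ge m\,c(S)$ there is a clean regular curve with $m$ points
of type $S$ and $\kappa'$ cusps, of degree at most
$$\frac23\kappa'+C_2.\tag 14$$

We may assume $s\ge1$. Put $\sigma=\sum m_ic(S_i)$. Choose integers
$0\le m_i'\le m_i$ so that $\sigma'=\sum m_i'c(S_i)$ is as large as
possible subject to $\sigma'\le\kappa$. Then
$$\sigma'\ge\min(\kappa,\sigma)-\max c(S_i).$$
Write $\kappa=\sum\kappa_i$ with $\kappa_i\ge m_i'c(S_i)$. For each
$i$ take a curve as in (14), with $m_i'$ points of type $S_i$ and
$\kappa_i$ cusps. Put the remaining points on a curve given by
Theorem 1. Up to a constant, the degrees add up to at most
$$\frac{2\kappa+\sigma-\min(\kappa,\sigma)}3
=\frac{\max(\kappa+\sigma,\,2\kappa)}3.$$
By (13) the total is less than $d$ if $C$ is large. Join these
curves and a general rational curve of the remaining degree by
Lemma 2.\qed\enddemo

For the singularities enumerated in [R1], the two theorems read as
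follows.

\proclaim{Corollary 7} There is an absolute constant $C$ with the
following properties.\par
(i) If $\kappa+t+\tau\le3d-C$ and $2\kappa\le3d-C$, the family of
irreducible rational plane curves of degree $d$ with $\kappa$ cusps,
$t$ tacnodes, $\tau$ ordinary triple points and otherwise only nodes
has a generically smooth component of dimension
$3d-1-\kappa-t-\tau$.\par
(ii) If $\delta\le4d-C$, the family of irreducible rational curves
of degree $d$ in $\P^3$ with $\delta$ nodes and no other
singularities has a generically smooth component of dimension
$4d-\delta$.
\endproclaim

\remark{Check} For tacnodes alone the construction can be done by
hand, with a triangle in place of the cycle $B\cup B^*$. Let
$\Gamma$ be the sextic $(P^2:Q^2:R^2)$, with $P,Q,R$ general binary
cubics. It is tangent to each coordinate line at three points. Let
$B_1,\dots,B_{\nu-1}$ run cyclically through the coordinate lines,
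joined at the vertices. Complete the chain by general lines
$B_0,B_\nu$ through the two end vertices, and attach $\Gamma$ to
$B_0$.

On each inner line $N_f$ has degree 3 and $E_b=\O(2)$, so the three
tacnodes give the isomorphism (12). With $\Gamma$ held fixed, the
admissible sections on an inner line form a 1-dimensional space,
whose nonzero members have poles at both nodes. Thus smoothing one
node of the chain forces the smoothing of all the others, and no
parameter is wasted. The tree has degree $\nu+7$ and carries
$3\nu-3$ tacnodes, and Lemma 3 adds at most 3 to the degree. So for
$d\ge12$ there are clean regular rational plane curves of degree $d$
with any number $t\le3d-33$ of tacnodes.
\endremark

\Refs\widestnumber\key{KMM}
\ref\key B\by E. Ballico\paper Nodal curves and components of the
Hilbert scheme of curves in $\P^r$ with the expected number of
moduli\jour arXiv:1304.5840\endref
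\ref\key BL\by J. Bryan and N.C. Leung\paper The enumerative
geometry of K3 surfaces and modular forms\jour J. Amer. Math. Soc.
\vol 13\yr 2000\pages 371-410\endref
\ref\key C\by X. Chen\paper A simple proof that rational curves on
K3 are nodal\jour Math. Ann.\vol 324\yr 2002\pages 71-104\endref
\ref\key DH\by S. Diaz and J. Harris\paper Geometry of the Severi
variety\jour Trans. Amer. Math. Soc.\vol 309\yr 1988\pages 1-34
\endref
\ref\key FP\by W. Fulton and R. Pandharipande\paper Notes on stable
maps and quantum cohomology\inbook Algebraic Geometry, Santa Cruz
1995\endref
\ref\key GH\by P. Griffiths and J. Harris\paper On the variety of
special linear systems on a general algebraic curve\jour Duke Math.
J.\vol 47\yr 1980\pages 233-272\endref
\ref\key GHS\by T. Graber, J. Harris and J. Starr\paper Families of
rationally connected varieties\jour J. Amer. Math. Soc.\vol 16
\yr 2003\pages 57-67\endref
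\ref\key GLS\by G.-M. Greuel, C. Lossen and E. Shustin\paper Plane
curves of minimal degree with prescribed singularities\jour Invent.
Math.\vol 133\yr 1998\pages 539-580\endref
\ref\key GS\by G.-M. Greuel and E. Shustin\paper Plane algebraic
curves with prescribed singularities\jour arXiv:2008.02640\endref
\ref\key HH\by R. Hartshorne and A. Hirschowitz\paper Smoothing
algebraic space curves\inbook Algebraic Geometry, Sitges 1983,
Lecture Notes in Math.\vol 1124\pages 98-131\endref
\ref\key KMM\by J. Koll\'ar, Y. Miyaoka and S. Mori\paper Rationally
connected varieties\jour J. Algebraic Geom.\vol 1\yr 1992
\pages 429-448\endref
\ref\key L\by S. Lefschetz\paper On the existence of loci with given
singularities\jour Trans. Amer. Math. Soc.\vol 14\yr 1913
\pages 23-41\endref
\ref\key M\by T. Mignon\paper An asymptotic existence theorem for
plane curves with prescribed singularities\jour arXiv:math/9904097
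\endref
\ref\key O\by S.Yu. Orevkov\paper On curves of degree 10 with 12
triple points\jour arXiv:2601.07809\endref
\ref\key R1\by Z. Ran\paper Enumerative geometry of divisorial
families of rational curves\jour arXiv preprint\yr 2002\endref
\ref\key R2\bysame\paper Normal bundles of rational curves in
projective spaces\jour Asian J. Math.\vol 11\yr 2007\pages 567-608
\endref
\ref\key Ro\by J. Ro\'e\paper Tacnodes and cusps
\jour arXiv:math/9905001\endref
\ref\key S\by G. Sacchiero\paper Fibrati normali di curve razionali
dello spazio proiettivo\jour Ann. Univ. Ferrara\vol 26\yr 1980
\pages 33-40\endref
\endRefs
\enddocument
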